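\documentclass[11pt]{amsart}
\usepackage[leqno]{amsmath}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[colorlinks=true,linktocpage]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbf{C}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\cen}{\mathrm{cen}}
\newcommand{\len}{\mathrm{len}}
\newcommand{\gen}{\mathrm{gen}}
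\newcommand{\osc}{\mathrm{osc}}

\begin{document}

\title[The sharp modulus of continuity for removability]{The sharp modulus of continuity\\ for conformal removability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider simply connected planar domains whose Riemann map has a prescribed modulus of continuity $\omega$. Jones and Makarov found the integral test on $\omega$ which decides whether the boundary of such a domain must have zero area. We show that if $\omega(t)=O((\log 1/t)^{-\beta})$ for some $\beta>1$, then the same test decides whether the boundary must be conformally removable. This closes the gap left by the removability theorems of Jones--Smirnov and Koskela--Nieminen. We also show that the statement is false for every $\beta<1$. As a step in the proof, we obtain a removability criterion for compact subsets of $\R^d$ which asks only that each point can be reached from the complement at a certain rate, with no uniformity in the point.
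\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\parindent 0pt
\setlength{\parskip}{0.20cm plus1mm minus1mm}

\section{Introduction}
\label{sec:intro}

A compact set $K\subseteq\C$ is \emph{conformally removable} if a homeomorphism of $\C$ which is conformal off $K$ is necessarily conformal everywhere. This notion comes up whenever a conformal structure is assembled from pieces. For instance, a removable Jordan curve is determined by its welding homeomorphism up to M\"obius transformations, and this is how uniqueness is obtained for the random weldings of \cite{ajks,she}. Sets of $\sigma$-finite length are removable and sets of positive area are not, but in between the size of a set does not decide the matter. Removability is usually deduced from a property of Sobolev functions. A compact set $K\subseteq\R^d$ is \emph{$W^{1,d}$-removable} if, for every open $V\supseteq K$, each continuous function on $V$ which lies in $W^{1,d}(V\setminus K)$ lies in $W^{1,d}(V)$.

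When $K$ bounds a simply connected domain, the quantity which one can most often estimate is the modulus of continuity of the Riemann map. Let $\omega\colon(0,\infty)\to(0,\infty)$ be non-decreasing with $\omega(t)\to0$ as $t\to0$; we call such a function a \emph{gauge}. We say that $\Omega$ is an \emph{$\omega$-domain} if there are a conformal map $\varphi$ of the unit disk $\D$ onto $\Omega$ and a constant $C$ so that
\[ |\varphi(\zeta)-\varphi(\zeta')|\leq C\omega(|\zeta-\zeta'|)\quad\text{for all distinct}\quad \zeta,\zeta'\in\D.\]
Extending the theorem of Jones \cite{jones} on John domains, Jones and Smirnov \cite{js} proved that the boundary of an $\omega$-domain is removable when $\omega$ is a power, and more generally when
\[ \omega(t)\leq\exp\Big(-\sqrt{\log(1/t)\log\log(1/t)}\,\big/\,o(1)\Big)\quad\text{as}\quad t\to0.\]
Koskela and Nieminen \cite{kn} removed the factor $\log\log(1/t)$. They did so by checking the criterion of \cite{js} that the quasihyperbolic distance to a base point is square integrable, and they showed that their condition is essentially sharp for this integrability. We refer to \cite{cned,ny} for more recent work on this criterion and its relatives.

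The known obstruction is area. Jones and Makarov \cite{jm} proved that the boundary of every $\omega$-domain has zero area if
\begin{equation}
\label{eqn:jm}
\int_0^{1/2}\left(\frac{\log\omega(t)}{\log t}\right)^2\frac{dt}{t}=\infty,
\end{equation}
and that this condition is sharp. These results do not meet. For the gauges given near $0$ by
\[ \omega_p(t)=\exp\Big(-\sqrt{\log(1/t)}\,(\log\log(1/t))^{-p}\Big),\]
\cite{kn} gives removability for $p<0$, \cite{jm} gives non-removable examples for $p>1/2$, and neither applies for $0<p\leq1/2$. To our knowledge, it has remained open whether~\eqref{eqn:jm} is the threshold for removability. Our main result is that it is, subject to a weak a priori bound on $\omega$.

\begin{theorem}
\label{thm:main}
Let $\omega$ be a gauge with $\omega(t)=O((\log 1/t)^{-\beta})$ as $t\to0$ for some $\beta>1$. Then the boundary of every $\omega$-domain is conformally removable if and only if~\eqref{eqn:jm} holds. In this case each such boundary is also $W^{1,2}$-removable.
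\end{theorem}

We record a few remarks on Theorem~\ref{thm:main}.
\begin{itemize}
\item For the gauges $\omega_p$, removability holds exactly when $p\leq1/2$.
\item Condition~\eqref{eqn:jm} holds as soon as $\omega(t_j)\leq\exp(-c\sqrt{\log(1/t_j)})$ for some $c>0$ and \emph{some} sequence $t_j\to0$. At all other scales Theorem~\ref{thm:main} needs only logarithmic decay, whereas \cite{js,kn} need stretched exponential decay in $\log(1/t)$ at every scale.
\item The new part is the sufficiency of~\eqref{eqn:jm}. Necessity goes back to \cite{jm}; we include a proof since it takes little extra work.
\end{itemize}

One might expect the a priori bound to be an artifact of the proof, since it plays no role for zero area. This is not so, and the exponent $1$ is the correct one.

\begin{theorem}
\label{thm:counterexample}
There exist a gauge $\omega$, a number $\alpha>0$, and a sequence $t_j\to0$ with
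\[ \omega(t)=O\left(\frac{\log\log(1/t)}{\log(1/t)}\right)\quad\text{as}\quad t\to0\qquad\text{and}\qquad \omega(t_j)\leq t_j^\alpha\quad\text{for all}\quad j,\]
and an $\omega$-domain whose boundary is not conformally removable. This gauge satisfies~\eqref{eqn:jm}, so Theorem~\ref{thm:main} fails for every $\beta<1$.
\end{theorem}

We do not decide the endpoint $\beta=1$.

Theorem~\ref{thm:main} comes from a pointwise criterion which holds in every dimension $d\geq2$ and makes no assumption on the topology of the complement.

\begin{definition}
\label{def:accessible}
Let $K\subseteq\R^d$ be compact and $x\in K$. A \emph{chain to $x$} is a sequence $(z_k)_{k\geq1}$ in $\R^d\setminus K$ with $z_k\to x$ and $|z_{k+1}-z_k|\leq\frac12\dist(z_k,K)$ for all $k$. We say that $x$ is \emph{well accessible} if there is a chain to $x$ for which the sums $\rho_k=\sum_{j\geq k}|z_j-x|$ are finite and
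\begin{equation}
\label{eqn:accessible}
\sum_{k=1}^\infty\left(\frac{\log^+(1/\rho_k)}{k}\right)^d=\infty.
\end{equation}
\end{definition}

\begin{theorem}
\label{thm:pointwise}
Let $d\geq2$ and let $K\subseteq\R^d$ be compact. Suppose that the points of $K$ which are not well accessible form a set of $\sigma$-finite $\CH^{d-1}$ measure. Then $K$ has Lebesgue measure zero and is $W^{1,d}$-removable. Moreover, every homeomorphism of $\R^d$ which is quasiconformal off $K$ is quasiconformal, and $K$ is conformally removable if $d=2$.
\end{theorem}

The rate in~\eqref{eqn:accessible} cannot be improved in any dimension (Remark~\ref{rem:higher}). In terms of the quasihyperbolic metric $k_\Omega$, which is the setting of \cite{kn}, we obtain the following.

\begin{corollary}
\label{cor:qh}
Let $\Omega\subseteq\R^d$ be a bounded domain and $z_0\in\Omega$. Suppose that $\dist(z,\partial\Omega)\leq\psi(k_\Omega(z_0,z))$ for all $z\in\Omega$, where $\psi$ is non-increasing, $\psi(l)=O(l^{-\beta})$ as $l\to\infty$ for some $\beta>2$, and $\int_1^\infty(l^{-1}\log^+(1/\psi(l)))^d\,dl=\infty$. Then the conclusions of Theorem~\ref{thm:pointwise} hold for $K=\partial\Omega$.
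\end{corollary}

We now describe where the method comes from. The argument of \cite{js} adds up a cost over all Whitney squares of the domain. Kavvadias, Miller, and Schoug \cite{kms4,kms} showed that such a global sum can be avoided, and used this to prove the removability of $\SLE_4$ and of certain non-simple $\SLE$ curves. They place a measure on the interface between complementary components, bound the mass of a set by a power of its diameter, and follow hyperbolic geodesics only to points which are typical for this measure. They also need good behavior only at some of the scales around each point. These two ideas are the starting point of the present work. In \cite{kms} the measure is the natural measure on the cut points of an $\SLE$, and the good scales are supplied by the independence properties of the Gaussian free field. Neither is available for a general $\omega$-domain, and Theorem~\ref{thm:pointwise} is not a consequence of their criterion, nor does it imply their results.

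We instead build the measure from the Sobolev function $u$ whose regularity is in question. Let $\Phi(x)=(x_1,\ldots,x_{d-1},u(x))$. Absolute continuity of $u$ on almost every line in the last coordinate direction follows once $\Phi(K)$ has measure zero. If it does not, we lift Lebesgue measure from $\Phi(K)$ to a measure $\mu$ on $K$. This measure automatically satisfies a diameter bound with exponent $d-1$. We use the bound to show that at $\mu$-typical points $u$ converges along a chain at least as fast as a power of $\rho_k$, although $u$ was only assumed to be continuous. We then show, by counting the scales at which a chain takes large steps, that a map with finite $d$-energy cannot approach a Lebesgue typical point of its target so quickly. This last step is a discrete form of the theorem of \cite{jm}. Related estimates were obtained through mean porosity in \cite{kr,nieminen}, and for Sobolev maps with a prescribed modulus of continuity by Kauranen and Koskela \cite{kk}. We need a version with no uniform modulus of continuity, and we give a short direct proof.

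\subsection*{Outline}
Section~\ref{sec:preliminaries} gathers standard facts and reduces removability to the statement that $\Phi(K)$ is null. In Section~\ref{sec:measure} we construct $\mu$ and estimate $u$ at its typical points. In Section~\ref{sec:scales} we bound the rate of approach to a typical point of the target and finish the proofs of the removability statements. Section~\ref{sec:sharpness} contains the examples, which give the other half of Theorem~\ref{thm:main} and Theorem~\ref{thm:counterexample}. Appendix~\ref{app:domains} explains how to turn these examples into simply connected domains.

\subsection*{Notation}
We identify $\C$ with $\R^2$. We write $|A|$ for Lebesgue measure, $\CH^{s}$ for Hausdorff measure, $B(z,r)$ for a closed ball, and $\log^+=\max(\log,0)$. The center and side length of a cube $Q$ are $\cen(Q)$ and $\len(Q)$. The notation $a\lesssim b$ means that $a\leq Cb$ with $C$ independent of the running indices and points.

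\section{Preliminaries}
\label{sec:preliminaries}

We review Whitney cubes in Section~\ref{subsec:whitney}, conformal maps in Section~\ref{subsec:conformal}, and the Beltrami equation in Section~\ref{subsec:beltrami}. In Section~\ref{subsec:criterion} we give the reduction which we will use to prove removability.

\subsection{Whitney cubes}
\label{subsec:whitney}

Let $K\subseteq\R^d$ be compact and non-empty and put $\delta(z)=\dist(z,K)$. Fix a Whitney decomposition of $\R^d\setminus K$, that is, a tiling by closed dyadic cubes with $\diam(Q)\leq\dist(Q,K)\leq4\diam(Q)$; see \cite[Chapter~VI]{stein}. Intersecting cubes have side lengths within a factor $4$ of each other. The concentric cubes $Q^*=\frac98Q$ avoid $K$ and have bounded overlap. Each ball $B(z,\delta(z)/2)$ with $z\notin K$ meets a bounded number of cubes, all of diameter comparable to $\delta(z)$. The constants depend only on $d$.

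The \emph{quasihyperbolic length} of a path $\gamma$ in $\R^d\setminus K$ is $\int_\gamma ds/\delta$. Since $\delta$ is $1$-Lipschitz, a path of quasihyperbolic length at most $1/4$ starting from $z$ stays in $B(z,\delta(z)/2)$. For a domain $\Omega$ we put $\delta_\Omega(z)=\dist(z,\partial\Omega)$ and let $k_\Omega$ be the metric on $\Omega$ obtained by minimizing $\int_\gamma ds/\delta_\Omega$. Any two points are joined by a geodesic for $k_\Omega$ \cite{go}.

Let $\CW$ be the set of Whitney cubes with $\dist(Q,K)\leq1$. We regard $\CW$ as a locally finite graph in which two cubes are adjacent if they intersect. Call $u\colon\R^d\to\R$ \emph{admissible} if it is continuous and lies in $W^{1,d}(V\setminus K)$ for every bounded open set $V$. Let $\pi(x)=(x_1,\ldots,x_{d-1})$ and let $u_S$ be the average of $u$ on a set $S$. For $x\in K$ and $Q\in\CW$ we set
\begin{equation}
\label{eqn:phi}
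\Phi(x)=(\pi(x),u(x)),\qquad \Phi(Q)=(\pi(\cen(Q)),u_Q),
\end{equation}
and we let $a(Q)$ be the maximum of $|\Phi(Q)-\Phi(Q')|$ over those $Q'\in\CW$ which intersect $Q$.

\begin{lemma}
\label{lem:energy}
If $u$ is admissible then $\sum_{Q\in\CW}a(Q)^d<\infty$.
\end{lemma}
\begin{proof}
If $Q,Q'$ intersect then $S=Q^*\cap(Q')^*$ has measure comparable to $|Q|$. The Poincar\'e and H\"older inequalities give
\[ |u_Q-u_S|\lesssim\len(Q)^{1-d}\int_{Q^*}|\nabla u|\lesssim\|\nabla u\|_{L^d(Q^*)},\]
and likewise for $Q'$. Hence $|\Phi(Q)-\Phi(Q')|^d\lesssim|Q|+\int_{Q^*\cup(Q')^*}|\nabla u|^d$. Now sum, using that the cubes $Q^*$ have bounded overlap and lie in a bounded set.
\end{proof}

\subsection{Conformal maps}
\label{subsec:conformal}

Let $\varphi\colon\D\to\Omega\subseteq\C$ be conformal and $\zeta\in\D$. The Koebe $1/4$ theorem and the Schwarz lemma give, respectively,
\begin{equation}
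\label{eqn:koebe}
(1-|\zeta|)|\varphi'(\zeta)|\leq4\delta_\Omega(\varphi(\zeta))\qquad\text{and}\qquad\log\frac1{1-|\zeta|}\leq2k_\Omega(\varphi(0),\varphi(\zeta));
\end{equation}
see \cite[Chapters~1 and~4]{pommerenke}. By the growth theorem in the disk of radius $1-|\zeta|$ centered at $\zeta$, if $|\zeta'-\zeta|\leq(1-|\zeta|)/10$ then
\begin{equation}
\label{eqn:growth}
|\varphi(\zeta')-\varphi(\zeta)|\leq\tfrac{10}{81}(1-|\zeta|)|\varphi'(\zeta)|\leq\tfrac12\delta_\Omega(\varphi(\zeta)).
\end{equation}

\subsection{The Beltrami equation}
\label{subsec:beltrami}

A compact set $K\subseteq\C$ of positive area is not conformally removable, as one sees by solving $\partial_{\bar z}f=\frac12\one_K\partial_zf$. For Theorem~\ref{thm:counterexample} we need the following existence theorem of Lehto \cite{lehto}, in the form given in \cite[Section~20.9]{aim}.

\begin{theorem}
\label{thm:lehto}
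Let $\nu\colon\C\to\C$ be measurable and compactly supported with $|\nu|<1$ a.e., and let $\CD=(1+|\nu|)/(1-|\nu|)$. Suppose that $\CD$ is locally integrable and that
\begin{equation}
\label{eqn:lehto}
\int_0^1\left(\int_0^{2\pi}\CD(w+re^{i\theta})\,d\theta\right)^{-1}\frac{dr}{r}=\infty\quad\text{for every}\quad w\in\C.
\end{equation}
Then there is a homeomorphism $H\colon\C\to\C$ in $W^{1,1}_{\rm loc}$ with $\partial_{\bar z}H=\nu\partial_zH$ a.e.
\end{theorem}

\subsection{A removability criterion}
\label{subsec:criterion}

\begin{lemma}
\label{lem:criterion}
Suppose that $|\Phi(K)|=0$ for every admissible $u$, and that the same is true after any permutation of the coordinates. Then the conclusions of Theorem~\ref{thm:pointwise} hold.
\end{lemma}
\begin{proof}
Taking $u(x)=x_d$ gives $|K|=0$. Let $u$ be continuous on an open set $V\supseteq K$ and in $W^{1,d}(V\setminus K)$. After multiplying by a cutoff function which equals $1$ near $K$, we may assume that $u$ is admissible. Almost every line $\ell$ parallel to a coordinate axis has the following properties: $u$ is locally absolutely continuous on $\ell\setminus K$, its derivative there is integrable on bounded sets, and, by Fubini's theorem, $u(\ell\cap K)$ has length zero. For $x,y\in\ell$ the set $u([x,y])$ contains the interval between $u(x)$ and $u(y)$, so
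\[ |u(x)-u(y)|\leq\int_{[x,y]\setminus K}|\nabla u|\,ds.\]
Thus $u$ is absolutely continuous on almost every such line, and $K$ is $W^{1,d}$-removable.

If a homeomorphism $f$ is quasiconformal off $K$, then $\int_{V\setminus K}\|Df\|^d\lesssim|f(V)|<\infty$ for bounded open $V$. Hence $f\in W^{1,d}_{\rm loc}(\R^d)$. As $|K|=0$, the distortion bound holds a.e., so $f$ is quasiconformal. If $d=2$ and $f$ is conformal off $K$, then $\partial_{\bar z}f=0$ a.e.\ and $f$ is conformal by Weyl's lemma.
\end{proof}

\section{A Frostman measure on the boundary}
\label{sec:measure}

Throughout this section $K\subseteq\R^d$ is compact and non-empty and $u$ is admissible. In Section~\ref{subsec:construction} we attach to $u$ a measure on $K$ which is non-zero precisely when $|\Phi(K)|>0$. In Section~\ref{subsec:trace} we show that, at typical points of this measure, the values of $u$ along a path of cubes converge at a rate governed by the path alone.

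\subsection{Construction of the measure}
\label{subsec:construction}

\begin{lemma}
\label{lem:measure}
There is a finite Borel measure $\mu$ on $K$ with the following properties.
\begin{enumerate}[(i)]
\item\label{it:push} The image of $\mu$ under $\Phi$ is Lebesgue measure restricted to $\Phi(K)$.
\item\label{it:frostman} There is $A<\infty$ so that $\mu(K\cap B(z,r))\leq Ar^{d-1}$ for all $z\in\R^d$ and $r\geq0$.
\item\label{it:null} Every subset of $K$ of $\sigma$-finite $\CH^{d-1}$ measure is $\mu$-null.
\end{enumerate}
\end{lemma}
\begin{proof}
For $(y,v)\in\Phi(K)$, let $t(y,v)$ be the least $t$ with $(y,t)\in K$ and $u(y,t)=v$. This function is lower semicontinuous because $K$ is compact and $u$ is continuous. Hence $\iota(y,v)=(y,t(y,v))$ is a Borel map $\Phi(K)\to K$, and $\Phi\circ\iota$ is the identity. Let $\mu$ be the image under $\iota$ of Lebesgue measure on $\Phi(K)$. Then~\eqref{it:push} holds. For a Borel set $S\subseteq K$ we have $\iota^{-1}(S)\subseteq\pi(S)\times u(S)$, so
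\[ \mu(S)\leq\diam(S)^{d-1}\,\osc_S(u).\]
This gives~\eqref{it:frostman}. If $\CH^{d-1}(S)<\infty$, we can cover $S$ by closed subsets $S_i$ of $K$ of arbitrarily small diameter with $\sum_i\diam(S_i)^{d-1}$ bounded. Since $u$ is uniformly continuous on $K$, this gives~\eqref{it:null}.
\end{proof}

\subsection{Boundary values at typical points}
\label{subsec:trace}

\begin{proposition}
\label{prop:trace}
For $\mu$-a.e.\ $x\in K$ there is $C_x<\infty$ so that the following is true. If $Q_0,Q_1,\ldots$ is an infinite path in $\CW$ with $\rho:=\sum_{j\geq0}|\cen(Q_j)-x|\leq1$, then
\[ |\Phi(Q_0)-\Phi(x)|\leq C_x\rho^{1/3}.\]
\end{proposition}
\begin{proof}
For $\lambda\geq1$, let
\[ Y_\lambda(x)=\sum_{Q\in\CW}a(Q)\,\one\{|\cen(Q)-x|\leq a(Q)/\lambda\}.\]
By Lemma~\ref{lem:measure}\eqref{it:frostman} and Lemma~\ref{lem:energy},
\[ \int Y_\lambda\,d\mu\leq A\lambda^{1-d}\sum_{Q\in\CW}a(Q)^d\lesssim\lambda^{-1}.\]
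Therefore $Y(x):=\sum_{i\geq0}2^{i/2}Y_{2^i}(x)$ is finite for $\mu$-a.e.\ $x$. Fix such a point and a path as in the statement.

We have $\diam(Q_j)\leq|\cen(Q_j)-x|\to0$. Thus $\Phi(Q_j)\to\Phi(x)$, and the path visits each cube finitely many times. By erasing loops, which does not increase $\rho$, we may assume that the $Q_j$ are distinct. For each $j$, either $a(Q_j)<\lambda|\cen(Q_j)-x|$ or $Q_j$ is counted in $Y_\lambda(x)$. Consequently
\[ |\Phi(Q_0)-\Phi(x)|\leq\sum_{j\geq0}a(Q_j)\leq\lambda\rho+Y_\lambda(x).\]
Taking $\lambda$ to be the power of $2$ in $[\rho^{-2/3},2\rho^{-2/3})$ gives the claim with $C_x=2+Y(x)$.
\end{proof}

\section{Good scales and the rate of approach}
\label{sec:scales}

We now work in the target of $\Phi$. In Section~\ref{subsec:rate} we show that a map of finite $d$-energy on a graph approaches almost every point of $\R^d$ too slowly for the series in~\eqref{eqn:accessible} to diverge. In Section~\ref{subsec:completion} we combine this with Proposition~\ref{prop:trace}.

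\subsection{The rate of approach to a typical point}
\label{subsec:rate}

Consider a connected, locally finite graph with a root $o$. Let $\gen(v)$ be one plus the graph distance from $o$ to $v$. Let $\Phi$ be a map from the vertices to $\R^d$, and suppose that $a(v)\geq0$ are numbers with $|\Phi(v)-\Phi(v')|\leq a(v)$ whenever $v'$ is adjacent to $v$. For $w\in\R^d$ and $k\geq1$, put
\[ r_k(w)=\min\{|\Phi(v)-w|:\gen(v)\leq k\}.\]

\begin{proposition}
\label{prop:rate}
If $\sum_va(v)^d<\infty$, then
\begin{equation}
\label{eqn:rate}
\sum_{k=1}^\infty\left(\frac{\log^+(1/r_k(w))}{k}\right)^d<\infty\quad\text{for Lebesgue a.e.}\quad w\in\R^d.
\end{equation}
\end{proposition}

The idea is as follows. A path which reaches scale $2^{-n}$ around $w$ in $k$ steps spends about $k/n$ steps on each scale, so its steps should have relative size about $n/k$. We charge $w$ for each step which is at least a small multiple of this size. The energy bounds the average charge, and the smaller steps are too short to carry the path across most of the scales.

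\begin{proof}[Proof of Proposition~\ref{prop:rate}]
\emph{Step 1. The charge is integrable.} Let $c=2^{-2d-4}$. For a vertex $v$ and an integer $n\geq2$, set
\[ \epsilon(v,n)=\frac{cn}{\gen(v)+n}.\]
We say that $(v,n)$ is \emph{wide} if $a(v)\geq\epsilon(v,n)2^{-n}$, and \emph{narrow} otherwise. Define
\[ Z_n(w)=\sum_{v\,:\,(v,n)\text{ wide}}\epsilon(v,n)^{d-1}\,2^na(v)\,\one\{|\Phi(v)-w|\leq2^{-n}\}.\]
For fixed $v$, each term of the sequence $(\epsilon(v,n)2^{-n})_{n\geq2}$ is at most $3/4$ times the previous one. Therefore
\[ \int\sum_{n\geq2}Z_n(w)\,dw\lesssim\sum_va(v)\sum_{n\,:\,(v,n)\text{ wide}}\big(\epsilon(v,n)2^{-n}\big)^{d-1}\leq4\sum_va(v)^d<\infty.\]
So for a.e.\ $w$ we have $\sum_nZ_n(w)<\infty$, and $w$ is not in the countable range of $\Phi$. Fix such a $w$ and let
\[ L_n=\min\{\gen(v):|\Phi(v)-w|\leq2^{-n}\}.\]
If some $L_n$ is infinite then $r_k(w)$ is bounded below and the series in~\eqref{eqn:rate} converges. We assume from now on that every $L_n$ is finite. Fix a power of two $N_0\geq2$ with $2^{-N_0}<|\Phi(o)-w|$. In what follows $N$ ranges over the powers of two with $N\geq N_0$, and
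\[ S_N=\frac{N^d}{(L_N+N)^{d-1}}.\]

\emph{Step 2. The charge on a block of scales.} We claim that
\begin{equation}
\label{eqn:block}
\sum_{n=N}^{2N-1}Z_n(w)\geq2^{-d-2}c^{d-1}(2S_{2N}-S_N).
\end{equation}
Let $L=L_{2N}$ and let $o=v_1,\ldots,v_L$ be a shortest path from $o$ to a vertex with $|\Phi(v_L)-w|\leq2^{-2N}$. Then $\gen(v_j)=j$. Write $p_j=|\Phi(v_j)-w|$. For $N\leq n<2N$, let $\tau$ be the first index with $p_\tau\leq2^{-n-1}$, let $\tau'$ be the last index before $\tau$ with $p_{\tau'}>2^{-n}$, and put $J_n=\{\tau'+1,\ldots,\tau\}$. Then $\sum_{j\in J_n}a(v_j)\geq2^{-n-1}$. Each $j\in J_n$ satisfies $p_j\leq2^{-n}$, so that $L_N\leq j\leq L_{2N}$, and also $p_{j-1}>2^{-n-1}$. Since $\epsilon(v_j,n)\geq cN/(L_{2N}+2N)$, we obtain
\begin{equation}
\label{eqn:all_steps}
\sum_{n=N}^{2N-1}\sum_{j\in J_n}\epsilon(v_j,n)^{d-1}2^na(v_j)\geq\frac N2\left(\frac{cN}{L_{2N}+2N}\right)^{d-1}=2^{-d-1}c^{d-1}S_{2N}.
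\end{equation}

The wide pairs contribute at most $\sum_{n=N}^{2N-1}Z_n(w)$ to the left side of~\eqref{eqn:all_steps}. Suppose that $j\in J_n$ and $(v_j,n)$ is narrow. Then $a(v_j)<2^{-n-2}$, and therefore $2^{-n-2}<p_j\leq2^{-n}$. For a given $j$, this can happen for at most two values of $n$. The corresponding term is at most $\epsilon(v_j,n)^d\leq(2cN/(j+N))^d$. Hence the narrow pairs contribute at most
\[ 2(2cN)^d\sum_{j\geq L_N}(j+N)^{-d}\leq4(2c)^dS_N=2^{-d-2}c^{d-1}S_N,\]
by the choice of $c$. This proves~\eqref{eqn:block}.

\emph{Step 3. Conclusion.} Summing~\eqref{eqn:block} over $N_0\leq N\leq N_1$ gives
\[ \sum_{N_0\leq N\leq N_1}S_{2N}\leq S_{N_0}+2^{d+2}c^{1-d}\sum_{n\geq2}Z_n(w).\]
Thus $\sum_NS_N<\infty$. In particular $S_N\to0$, which forces $L_N\geq N$ for all large $N$. It follows that $\sum_NN^d/L_N^{d-1}<\infty$. If $2^{-2N}<r_k(w)\leq2^{-N}$ then $k\geq L_N$, so these values of $k$ contribute at most
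\[ (2N)^d\sum_{k\geq L_N}k^{-d}\leq2^{d+1}N^d/L_N^{d-1}\]
to the series in~\eqref{eqn:rate}. The remaining $k$ have $r_k(w)>2^{-N_0}$ and contribute a finite amount.
\end{proof}

\subsection{Completion of the proof}
\label{subsec:completion}

\begin{proof}[Proof of Theorem~\ref{thm:pointwise}]
We may assume that $K\neq\emptyset$. The hypothesis does not depend on the order of the coordinates, so by Lemma~\ref{lem:criterion} it is enough to show that $|\Phi(K)|=0$ for every admissible $u$. Let $\mu$ be the measure from Lemma~\ref{lem:measure}, and suppose for a contradiction that $\mu\neq0$.

Choose a root in each of the countably many components of $\CW$. By Lemma~\ref{lem:energy}, Proposition~\ref{prop:rate} applies in each component to the map $\Phi$ from~\eqref{eqn:phi}. By Lemma~\ref{lem:measure}\eqref{it:push}, for $\mu$-a.e.\ $x$ the series in~\eqref{eqn:rate} converges at $w=\Phi(x)$ for all components. By Lemma~\ref{lem:measure}\eqref{it:null}, $\mu$-a.e.\ $x$ is well accessible. We can therefore fix a point $x$ which has both of these properties and for which the conclusion of Proposition~\ref{prop:trace} holds.

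Let $(z_k)$ and $(\rho_k)$ be as in Definition~\ref{def:accessible}, and take $k_0$ so that $|z_k-x|\leq1$ for $k\geq k_0$. For $k\geq k_0$, choose $P_k\in\CW$ containing $z_k$. The segment $[z_k,z_{k+1}]$ lies in $B(z_k,\delta(z_k)/2)$, and $\delta(z_k)\leq|z_k-x|$. So $P_k$ and $P_{k+1}$ are joined by a path in $\CW$ made of a bounded number of cubes $Q$, each of which meets this segment and satisfies $|\cen(Q)-x|\lesssim|z_k-x|$. Concatenating these paths from $P_k$ onwards and applying Proposition~\ref{prop:trace}, we get
\[ |\Phi(P_k)-w|\lesssim\rho_k^{1/3}\quad\text{for all large}\quad k.\]
The cubes $P_k$ all lie in one component of $\CW$, and there is an integer $M$ with $\gen(P_k)\leq Mk$ for all $k\geq k_0$. In that component we thus have $r_{Mk}(w)\lesssim\rho_k^{1/3}$, so that
\[ \log^+(1/\rho_k)\leq3\log^+(1/r_{Mk}(w))+O(1).\]
By~\eqref{eqn:rate}, the series in~\eqref{eqn:accessible} converges. This is the desired contradiction.
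\end{proof}

\begin{proof}[Proof of the sufficiency in Theorem~\ref{thm:main}]
Suppose that~\eqref{eqn:jm} holds, and let $\Omega=\varphi(\D)$ be an $\omega$-domain. The map $\varphi$ extends continuously to the closed disk, so each $x\in\partial\Omega$ equals $\varphi(\xi)$ for some $\xi\in\partial\D$. Let $b=9/10$. By~\eqref{eqn:growth}, the points $z_k=\varphi((1-b^k)\xi)$ form a chain to $x$, and $|z_k-x|\lesssim\omega(b^k)$. Choose $\theta>0$ with $\beta(1-\theta)>1$. Then
\[ \rho_k\lesssim\sum_{j\geq k}\omega(b^j)\lesssim\omega(b^k)^\theta\sum_{j\geq k}j^{-\beta(1-\theta)}\lesssim\omega(b^k)^\theta.\]
Since $\omega$ is monotone, \eqref{eqn:jm} is equivalent to $\sum_k(k^{-1}\log^+(1/\omega(b^k)))^2=\infty$. Hence every point of $\partial\Omega$ is well accessible, and Theorem~\ref{thm:pointwise} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:qh}]
Fix $x\in\partial\Omega$ and $x_i\in\Omega$ with $x_i\to x$. Let $\gamma_i$ be a geodesic for $k_\Omega$ from $z_0$ to $x_i$, parameterized by quasihyperbolic length. The lengths of these geodesics tend to $\infty$. The Euclidean speed of $\gamma_i$ at time $l$ is $\delta_\Omega(\gamma_i(l))$, which lies between $e^{-l}\delta_\Omega(z_0)$ and $\psi(l)$. Along a subsequence, $\gamma_i(k/4)$ converges for every $k$ to a point $z_k\in\Omega$. These points form a chain to $x$ with $|z_k-x|\leq\int_{k/4}^\infty\psi$. If $\theta>0$ and $\beta(1-\theta)>2$, then $\rho_k\lesssim\psi(k/4)^\theta\sum_{j\geq k}j^{1-\beta(1-\theta)}\lesssim\psi(k/4)^\theta$. So $x$ is well accessible.
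\end{proof}

\section{Sharpness}
\label{sec:sharpness}

In Section~\ref{subsec:positive_area} we prove the necessity of~\eqref{eqn:jm}, and in Section~\ref{subsec:zero_area} we prove Theorem~\ref{thm:counterexample}. In each case we build a non-removable product of Cantor sets and then place it in the boundary of a simply connected domain, using the following lemma.

Let $R=[-1,2]^2$ and let $K\subseteq[0,1]^2$ be compact, non-empty, and nowhere dense. We refer to the quasihyperbolic length of a path in $R\setminus K$ as its \emph{cost}. For $z\in R\setminus K$, let $q(z)$ be the infimum of the costs of such paths from the corner $z_*=(-1,-1)$ to $z$, and set
\[ \sigma(l)=\sup\{\delta(z):z\in R\setminus K,\ q(z)\geq l\}.\]

\begin{lemma}
\label{lem:domain}
There is a universal constant $c_0\in(0,1)$ with the following property. If $q<\infty$ on $R\setminus K$, then there is a conformal map $\varphi$ of $\D$ onto a bounded domain $\Omega$ with $K\subseteq\partial\Omega$ so that, for all large $k$,
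\[ \sup_{|\zeta-\zeta'|\leq e^{-k}}|\varphi(\zeta)-\varphi(\zeta')|\lesssim e^{-c_0k}+\int_{c_0k}^\infty\sigma(l)\,dl.\]
\end{lemma}

The proof is given in Appendix~\ref{app:domains}. Note that if $K$ is not conformally removable, then neither is the larger set $\partial\Omega$.

\subsection{Boundaries of positive area}
\label{subsec:positive_area}

\begin{proof}[Proof of the necessity in Theorem~\ref{thm:main}]
Suppose that the integral in~\eqref{eqn:jm} is finite. The function $n(k)=\log_2^+(1/\omega(e^{-k}))$ is non-decreasing and $\int_1^\infty(n(k)/k)^2dk<\infty$. In particular $n(k)=O(\sqrt k)$. For $l\geq1$ and integers $i\geq1$, let
\[ m(l)=n(3l/c_0)+2\log_2l\qquad\text{and}\qquad\epsilon_i=\int_1^\infty\one\{m(l)\geq i\}\frac{m(l)}{l^2}\,dl>0.\]
Then $\sum_i\epsilon_i\leq\int_1^\infty(m(l)/l)^2dl<\infty$. Moreover $\epsilon_i\geq m(l)/l$ whenever $i\leq m(l)$, so
\begin{equation}
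\label{eqn:time}
\sum_{1\leq i\leq m(l)}\epsilon_i^{-1}\leq l.
\end{equation}
Choose $i_0$ with $\sum_{i\geq i_0}\epsilon_i\leq1/4$, and put $K=F\times F$, where
\[ F=\{y\in[0,1]:\dist(y,2^{-i}\Z)\geq\epsilon_i2^{-i}\text{ for all }i\geq i_0\}.\]
This set is compact and nowhere dense, and $|F|\geq1/2$.

For $i\geq i_0$, the lines of the grid $2^{-i}\Z^2$ are at distance at least $\epsilon_i2^{-i}$ from $K$. Moving along them, we can join a point of $R\cap2^{-i}\Z^2$ to a point of $R\cap2^{-i+1}\Z^2$ at cost at most $2/\epsilon_i$. A point $z\in R$ with $\delta(z)\geq2^{2-i}$ can be joined to $R\cap2^{-i}\Z^2$ at cost at most $1$. Thus $q$ is finite on $R\setminus K$. By~\eqref{eqn:time}, for large $l$ we have $q(z)\leq2l+O(1)<3l$ whenever $\delta(z)\geq8\cdot2^{-m(l)}$. It follows that for large $l$,
\[ \sigma(l)\leq8\cdot2^{-m(l/3)}=72\,l^{-2}2^{-n(l/c_0)}.\]
The map from Lemma~\ref{lem:domain} therefore has oscillation $\lesssim e^{-c_0k}+2^{-n(k)}\lesssim\omega(e^{-k})$ at distance $e^{-k}$ for large $k$. So $\Omega$ is an $\omega$-domain. Its boundary has positive area and is not conformally removable.
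\end{proof}

\begin{remark}
\label{rem:higher}
The same construction shows that~\eqref{eqn:accessible} is sharp in every dimension. Let $\rho_k$ be positive numbers decreasing to $0$ for which the series in~\eqref{eqn:accessible} converges. With $M$ a large constant depending only on $d$, put
\[ m(l)=\log_2^+(1/\rho_{\lceil Ml\rceil})+2\log_2l\qquad\text{and}\qquad\epsilon_i^{d-1}=\int_1^\infty\one\{m(l)\geq i\}\frac{m(l)^{d-1}}{l^d}\,dl.\]
Then $\sum_i\epsilon_i^{d-1}<\infty$ and $\sum_{1\leq i\leq m(l)}\epsilon_i^{-1}\lesssim l$. Remove from $[0,1]^d$ the open $\epsilon_i2^{-i}$-neighborhoods of the edges of the grid $2^{-i}\Z^d$ for all $i\geq i_0$. For large $i_0$, the remaining set $K$ has positive measure. Given $x\in K$, we can pass from a point of $2^{-i+1}\Z^d$ nearest to $x$ to a point of $2^{-i}\Z^d$ nearest to $x$ in $O(1/\epsilon_i)$ steps of a chain, by following grid edges. This produces a chain to $x$ with $|z_k-x|\lesssim2^{-m(k/M)}\lesssim k^{-2}\rho_k$ for $k\geq M$. Hence $\sum_{j\geq k}|z_j-x|\lesssim\rho_k$ at every point of $K$.
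\end{remark}

\subsection{A non-removable boundary of zero area}
\label{subsec:zero_area}

The set in Theorem~\ref{thm:counterexample} is the product of a very thin Cantor set and a Cantor set of positive length. Sets of this form have long served as non-removable examples; see Kaufman \cite{kaufman} and Wu \cite{wu}. In those works the gaps of the second factor are not tied to a bound on the Riemann map. Here we need them to be fairly wide, and we correct the resulting distortion with Theorem~\ref{thm:lehto}.

\begin{proof}[Proof of Theorem~\ref{thm:counterexample}]
\emph{Step 1. Setup.} Let $s_0=1$ and $M_0=16$. For $j\geq1$ let $s_j=2^{-n_j}$ and $M_j=n_j2^{n_j}$, where $n_j$ is a power of two which is chosen below and satisfies $n_j\geq jM_{j-1}$. Put $h_j=s_j/M_j$. All of these numbers are powers of two, $s_{j+1}\leq h_j/4$, and $\sum_{j\geq0}4/M_j<1$.

Let $E_0=F_0=[0,1]$. Inductively, $E_j$ has $N_j=M_0\cdots M_{j-1}$ components of length $s_j$, and $F_j$ is a union of intervals of the form $[ms_j,(m+1)s_j]$ with $m\in\Z$. To obtain $E_{j+1}$, divide each component of $E_j$ into $M_j$ intervals of length $h_j$ and keep the closed subinterval of length $s_{j+1}$ at the left end of each. To obtain $F_{j+1}$, replace each $[ms_j,(m+1)s_j]\subseteq F_j$ by $[ms_j+h_j,(m+1)s_j-h_j]$. Set
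\[ E=\bigcap_jE_j,\qquad F=\bigcap_jF_j,\qquad K_j=E_j\times F_j,\qquad K=E\times F.\]
Then $|E|=0$. The gaps of $E_{j+1}$ and of $F_{j+1}$ have length at least $3h_j/4$. Each point of $E_j$ is within $h_j$ of $E$ and each point of $F_j$ is within $2h_j$ of $F$, so each point of $K_j$ is within $3h_j$ of $K$. Finally, let
\[ A_j=1+\sum_{i<j}\Big(|E_i|^{-1}+\sum_{l\leq i}h_l^{-1}\Big).\]
This number is determined by $n_1,\ldots,n_{j-1}$, and we choose $n_j$ so large that in addition
\begin{equation}
\label{eqn:nj}
\log_2n_j\geq jA_j^2.
\end{equation}

\emph{Step 2. The modulus of continuity.} Let $\CN_j$ be the set of $(x,y)\in R$ with $\dist(x,E)\geq h_j/4$ or $\dist(y,F)\geq h_j/4$. We make two observations.
\begin{enumerate}[(a)]
\item\label{it:a} If $z\in R$ and $\dist(z,K_{j+1})\geq\eta$ with $\eta\in(0,1]$, then $z$ can be joined to $\CN_j$ at cost $O(\log(2/\eta))$. Indeed, one coordinate of $z$ is at distance at least $\eta/2$ from the corresponding factor of $K_{j+1}$. We move it away from that factor until the distance is at least $h_j/4$, which the lengths of the gaps allow.
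\item\label{it:b} Each $z\in\CN_{j+1}$ can be joined to $\CN_j$ at cost $O(M_{j+1})$. Indeed, if $\dist(y,F)<h_{j+1}/4$ then we first move vertically, by at most $s_{j+1}$, to a height in $s_{j+1}\Z$. We then move horizontally, by at most $2s_{j+1}$, until $\dist(x,E_{j+1})\geq s_{j+1}$. Both moves take place at distance at least $h_{j+1}/4$ from $K$. Now apply~\eqref{it:a} with $\eta=s_{j+1}$.
\end{enumerate}
The function $q$ is bounded on $\CN_0$, so~\eqref{it:b} gives $q\lesssim M_0+\cdots+M_j\lesssim M_j$ on $\CN_j$. If $\delta(z)\geq6h_{j+1}$ then $\dist(z,K_{j+1})\geq\delta(z)/2$, and~\eqref{it:a} gives $q(z)\leq C_1(M_j+\log^+(1/\delta(z)))$ for a constant $C_1\geq1$. Hence $q$ is finite on $R\setminus K$, and
\[ \sigma(l)\leq6h_{j+1}+e^{-l/(2C_1)}\quad\text{for}\quad l\geq2C_1M_j.\]
Let $\varphi$ and $\Omega$ be given by Lemma~\ref{lem:domain}, and let $\omega(t)=\sup_{|\zeta-\zeta'|\leq t}|\varphi(\zeta)-\varphi(\zeta')|$. Since $h_iM_i=s_i$, there is $c>0$ so that for large $j$,
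\[ \omega(e^{-k})\lesssim e^{-ck}+\sum_{i>j}h_iM_i\lesssim e^{-ck}+s_{j+1}\quad\text{whenever}\quad2C_1M_j\leq c_0k\leq2C_1M_{j+1}.\]
In this range $s_{j+1}=n_{j+1}/M_{j+1}\leq(\log_2M_{j+1})/M_{j+1}\lesssim(\log k)/k$, which is the first bound in the theorem. For large $j$ the range contains $k=n_{j+1}$, where $s_{j+1}=2^{-k}$. This gives the second bound, with $t_j=e^{-n_j}$ for large $j$ and some $\alpha>0$. By monotonicity, the part of the integral in~\eqref{eqn:jm} over $(0,t_j)$ is then at least $\alpha^2n_j$, so~\eqref{eqn:jm} holds. It remains to show that $K$ is not conformally removable.

\emph{Step 3. A homeomorphism which gives $K$ positive area.} Let $f_j(x)=|E_j\cap[0,x]|/|E_j|$ for $x\in[0,1]$ and $f_j(x)=x$ otherwise. The difference $g_j=f_{j+1}-f_j$ vanishes outside $E_j$, and $|g_j|\leq1/N_{j+1}$. Let
\[ \chi_j(y)=\min\{1,\dist(y,\R\setminus F_{j+1})/h_j\},\qquad X_j=\chi_0\cdots\chi_j,\qquad X_{-1}=1.\]
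Define $u(x,y)=x+\sum_{i\geq0}X_i(y)g_i(x)$. The series converges uniformly and its $i$th term vanishes outside $K_i$. Its partial sums are the Lipschitz functions
\begin{equation}
\label{eqn:partial}
u_j=x+\sum_{i<j}X_ig_i=\sum_{i<j}(X_{i-1}-X_i)f_i+X_{j-1}f_j,
\end{equation}
which are non-decreasing in $x$. Hence
\[ G(x,y)=\big(\tfrac12(x+u(x,y)),\,y\big)\]
is an orientation-preserving homeomorphism of $\C$ which is the identity outside $[0,1]^2$. Its inverse is $2$-Lipschitz on each horizontal line, so $|G^{-1}(S)|\leq2|S|$ for Borel sets $S$. Since $u=u_j$ off $K_j$, the map $G$ is locally bi-Lipschitz off $K$.

We have
\begin{equation}
\label{eqn:taper}
|\{y\in F_j:\chi_j(y)<1\}|\leq4/M_j\qquad\text{and}\qquad\int(\chi_j')^2\,dy\leq2/(s_jh_j).
\end{equation}
In particular, the set of $y$ with $\chi_j(y)=1$ for all $j$ has positive length. For such $y$, the function $u(\cdot,y)=\lim_jf_j$ is constant on each component of $[0,1]\setminus E$, so $G(E\times\{y\})$ has length $1/2$. Therefore $|G(K)|>0$.

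\emph{Step 4. The distortion of $G$.} The function $X_{j-1}f_j'$ vanishes a.e.\ on $[0,1]^2\setminus K_j$. So~\eqref{eqn:partial} shows that, a.e.\ on $[0,1]^2\setminus K$,
\[ \|DG\|\leq1+|\nabla u|\leq1+\sum_{i\geq0}b_i,\quad\text{where}\quad b_i=(X_{i-1}-X_i)f_i'+|X_i'g_i|.\]
We have $b_i\leq|E_i|^{-1}+\sum_{l\leq i}h_l^{-1}$. By~\eqref{eqn:taper}, $\|X_i'\|_{L^2}\leq\sum_{l\leq i}\|\chi_l'\|_{L^2}\lesssim(s_ih_i)^{-1/2}$. Using~\eqref{eqn:taper} again together with $|E_i|=N_is_i$, we get for $i\geq1$ that
\[ \int_{[0,1]^2}b_i^2\lesssim\frac1{M_i|E_i|}+\frac{|E_i|}{s_ih_iN_{i+1}^2}=\frac2{N_is_iM_i}\leq\frac2{n_i}.\]
Thus, for every $j\geq1$, we have $\|DG\|\leq A_j+T_j$ a.e.\ on $\C\setminus K$, where $T_j=\one_{[0,1]^2}\sum_{i\geq j}b_i$ satisfies $\int T_j^2\lesssim1/n_j$.

Let $\nu$ be the Beltrami coefficient of $G^{-1}$ off $G(K)$, let $\nu=0$ on $G(K)$, and let $\CD$ be as in Theorem~\ref{thm:lehto}. Off $K$ we have $\CD\circ G=\|DG\|^2/\det DG$ a.e. Changing variables, for every $w\in\C$ and $r\geq n_j^{-1/2}$ we obtain
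\[ \int_{B(w,2r)}\CD\leq4\pi r^2+\int_{G^{-1}(B(w,2r))\setminus K}\|DG\|^2\lesssim A_j^2r^2+\frac1{n_j}\lesssim A_j^2r^2.\]
In particular $\CD$ is locally integrable. By the Cauchy--Schwarz inequality, the part of the integral in~\eqref{eqn:lehto} over $[r,2r]$ is at least $r^2/\int_{B(w,2r)}\CD\gtrsim A_j^{-2}$. Summing over dyadic $r\in[n_j^{-1/2},1/2]$ and using~\eqref{eqn:nj}, the whole integral is $\gtrsim j$. Since $j$ is arbitrary, \eqref{eqn:lehto} holds.

\emph{Step 5. Conclusion.} Let $H$ be the homeomorphism given by Theorem~\ref{thm:lehto}. Off $G(K)$ the function $\CD$ is locally bounded, so $H$ and $G^{-1}$ are locally quasiconformal there, with the same Beltrami coefficient. Hence $H\circ G$ is a homeomorphism of $\C$ which is conformal off $K$.

Suppose that it were conformal on $\C$, and thus affine. Then $G^{-1}$ would be an affine function of $H$, and so would satisfy the Cauchy--Riemann equations a.e.\ on $G(K)$. Writing $G^{-1}(x,y)=(g(x,y),y)$, this gives $\partial_xg=1$ a.e.\ on $G(K)$. On the other hand, $g(\cdot,y)$ is increasing and Lipschitz, and it maps the slice of $G(K)$ at height $y$ into the null set $E$. So $\partial_xg=0$ a.e.\ on $G(K)$. This contradicts $|G(K)|>0$. Therefore $K$, and with it $\partial\Omega$, is not conformally removable.
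\end{proof}

\appendix

\section{From compact sets to simply connected domains}
\label{app:domains}

Here we prove Lemma~\ref{lem:domain}. The device of opening the Whitney squares to one another along a spanning tree goes back to Jones \cite{jones}.

\begin{proof}[Proof of Lemma~\ref{lem:domain}]
\emph{Step 1. The domain.} Let $\CV$ be the set of Whitney squares of $\C\setminus K$ which meet $R$. Call two squares neighbors if they share a segment of positive length. Fix $Q_*\in\CV$ containing $z_*$, and let $D(Q)$ be the distance from $Q_*$ to $Q$ in the resulting graph. A path of cost $l$ meets $O(l+1)$ squares, and these form a connected set in the graph. Hence
\begin{equation}
\label{eqn:depth}
D(Q)\leq C(q(z)+1)\quad\text{for}\quad z\in Q\cap R,
\end{equation}
where $C$ is universal. For each $Q\neq Q_*$, choose a neighbor $\widehat Q$ with $D(\widehat Q)=D(Q)-1$, and let $e_Q$ be the segment $Q\cap\widehat Q$ without its endpoints. It is a side of the smaller of the two squares. Let $\Omega$ be the union of the interiors of the squares in $\CV$ and the segments $e_Q$.

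The set $\Omega$ is open and bounded. If we add the squares in order of increasing $D$, each new square is attached along a single open segment. So $\Omega$ is an increasing union of simply connected domains, and is itself simply connected. It avoids $K$ and its closure contains $R$, so $K\subseteq\partial\Omega$. Let $\varphi\colon\D\to\Omega$ be conformal with $\varphi(0)=\cen(Q_*)$.

\emph{Step 2. Distances in $\Omega$.} Passing through the midpoint of $e_Q$ shows that $k_\Omega(\cen(Q),\cen(\widehat Q))$ is bounded by a universal constant. Let $z\in\Omega\cap Q$, and put $z_t=z+t(\cen(Q)-z)$ for $t\in[0,1]$. Then $\delta_\Omega(z_t)\geq t\,\len(Q)/2$ and $\delta_\Omega(z_t)\geq\delta_\Omega(z)-t\,\len(Q)$. It follows that $\delta_\Omega(z_t)\geq(\delta_\Omega(z)+t\,\len(Q))/5$, and therefore
\begin{equation}
\label{eqn:k_omega}
k_\Omega(\varphi(0),z)\leq CD(Q)+5\log\big(1+\len(Q)/\delta_\Omega(z)\big)
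\end{equation}
with $C$ universal.

\emph{Step 3. The Riemann map.} Suppose that $1-|\zeta|=e^{-k}$ with $k$ large, and that $z=\varphi(\zeta)$ lies in $Q$. Pick $z'\in Q\cap R$. By~\eqref{eqn:koebe}, one of the two terms on the right side of~\eqref{eqn:k_omega} is at least $k/4$. If it is the second, then $\delta_\Omega(z)\lesssim e^{-2c_0k}$ for a small universal $c_0>0$. If it is the first, then~\eqref{eqn:depth} gives $q(z')\geq2c_0k$, after decreasing $c_0$ if necessary, and so $\delta_\Omega(z)\leq\delta(z)\leq2\delta(z')\leq2\sigma(2c_0k)$. In both cases~\eqref{eqn:koebe} yields
\[ (1-|\zeta|)|\varphi'(\zeta)|\lesssim\Sigma(k):=e^{-2c_0k}+\sigma(2c_0k).\]
By the maximum principle, $|\varphi'|\lesssim e^k\Sigma(k)$ on $B(0,1-e^{-k})$. Given $\zeta,\zeta'\in\D$ with $|\zeta-\zeta'|\leq e^{-k}$, we move each of them radially into this disk if it is not already there, and join the resulting points by a segment. Since $\Sigma$ is non-increasing,
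\[ |\varphi(\zeta)-\varphi(\zeta')|\lesssim\Sigma(k)+\int_k^\infty\Sigma(l)\,dl\leq\int_{k-1}^\infty\Sigma(l)\,dl\lesssim e^{-c_0k}+\int_{c_0k}^\infty\sigma(l)\,dl.\qedhere\]
\end{proof}

\end{document}
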